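\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{para}[theorem]{}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cZ}{{\mathcal Z}}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\centerline{\bf Hyperbolicity of Generic Hypersurfaces of Optimal Degree}
\centerline{\bf in Complex Projective Space}

\bigbreak
\tableofcontents

\setcounter{section}{-1}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\section{\sc Introduction}

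Siu \cite{Si15} proved that a generic hypersurface of sufficiently high degree in $\PP_n$ is hyperbolic, and that so is its complement. We prove both statements with the optimal lower bound for the degree in all but finitely many cases, and with a linear bound in every dimension. Here {\it generic} always means outside a proper Zariski-closed subset of the space of equations, and {\it very general} means outside a countable union of such subsets. We put $d_0=\exp(10^6)$; no effort has been made to lower this absolute constant.

\begin{theorem}\label{main}
Let $n\geq3$ and assume that
\begin{equation}\label{range}
d\geq\max(2n-2,\,d_0)\qquad\text{or}\qquad d\geq100(n+100).
\end{equation}
Then a generic hypersurface $X$ of degree $d$ in $\PP_n$ is Kobayashi hyperbolic. In particular, every holomorphic map $\CC\to X$ is constant.
\end{theorem}

\begin{theorem}\label{complement}
Let $n\geq2$ and assume that $d\geq\max(2n+1,\,d_0)$ or $d\geq100(n+100)$. Then for a generic hypersurface $X$ of degree $d$ in $\PP_n$ the complement $\PP_n-X$ is hyperbolically embedded in $\PP_n$. In particular, every holomorphic map $\CC\to\PP_n-X$ is constant.
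\end{theorem}

The bounds $2n-2$ and $2n+1$ are sharp. Every hypersurface of degree $2n-3$ contains a line, and a generic hypersurface of degree $2n$ meets some line in only two points \cite{Za87}. Both theorems are deduced from the following one.

\begin{theorem}\label{criterion}
Let $n\geq2$ and assume \eqref{range}. The space of hypersurfaces of degree $d$ has a Zariski-closed subset $\cZ$ of codimension $>d$ such that the following hold for every nonsingular $X\notin\cZ$.
\begin{itemize}
\item[(a)] If $X$ contains no curve of geometric genus $\leq1$ and degree $\leq d^n$, then $X$ is hyperbolic.
\item[(b)] If, in addition, no rational curve of degree $\leq d^n$ has a normalization with at most two points over $X$, then $\PP_n-X$ is hyperbolically embedded in $\PP_n$.
\end{itemize}
\end{theorem}

\begin{para}{\it Earlier Work.}
A second proof of Siu's theorems, by Wronskians, was given by Brotbek \cite{Br17} and Brotbek--Deng \cite{BD19}; see \cite{De20} for a survey. For generic hypersurfaces of arbitrary dimension the best bound so far was
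$$d\geq16(2n-3)^3(10n-11),$$
due to B\'erczi--Kirwan \cite{BK24}, who used a reduction of Riedl--Yang \cite{RY22}; see also \cite{Ca24}. For surfaces in $\PP_3$ and for complements of plane curves, the bounds in \cite{XZ26} and \cite{CHLX26} are much smaller than ours.

The closest result is the recent theorem of Guo--Hou--Xie \cite{GHX26}. For $n\geq9\cdot10^{13}$ they reach the thresholds $2n-2$ and $2n+1$ for {\it almost every} hypersurface, in the sense of Lebesgue measure, and they compute the Hausdorff dimension of the exceptional set. They announce that a companion paper extends the thresholds to $n\geq13$. A set of measure zero can be Zariski dense, and in \cite[\S1.8]{GHX26} they ask whether their conclusions hold on a Zariski-open set. Theorems \ref{main} and \ref{complement} answer this question for all large $n$. Their proofs do not use the results of \cite{GHX26}.
\end{para}

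\begin{para}{\it The Auxiliary Polynomial.}
Let $F$ be the equation of $X$. As in \cite{Si15}, our jet differential is obtained by linear algebra. It is a polynomial $P$ of degree at most $p$, with constant coefficients, in the first $k$ derivatives of the homogeneous coordinates. It vanishes to order $b$ where the first $k$ derivatives of $F$ vanish, and $b/p$ can be made close to $1/(n+1)$. Equations and unknowns are compared by a large deviation estimate, in the spirit of Roth's method \cite{FW94} and of Demailly's probabilistic treatment of jets \cite{De11}. The genericity of $F$ serves to make $P$ vary holomorphically with $F$.
\end{para}

\begin{para}{\it Heights in Place of Slanted Vector Fields.}
Siu differentiates a jet differential by slanted vector fields, whose pole order grows with $k$. We take instead the leading form of the Taylor expansion of $P$, in the equation and the jet together, along a given entire curve $f$. It is a symmetric tensor over the field of meromorphic functions on $\CC$. A tensor product inequality of Faltings--W\"ustholz type then gives
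$$b\beta\leq(1+\lambda)p$$
whenever a certain lower bound with constants $\beta,\lambda$ holds for the heights of moving spaces of linear functionals on the equations. The constant $\lambda$ plays the role of the pole order.

For functionals of order zero, such bounds go back to Clemens \cite{Cl86} and are central in \cite{GHX26}. The special role of lines appears in \cite{CR04}. Our main step, Proposition \ref{height}, carries the bound over to jets of high order with almost no loss. One can take $\beta$ near $d$ and $\lambda$ near $1$, which forces $d\leq(2+o(1))n$. In the absence of special lines, the coefficient $2$ drops below $1.99$.
\end{para}

\begin{para}{\it What Is Not Proved.}
Finitely many pairs $(n,d)$ in the range of Kobayashi's conjecture, all with $d<d_0$, remain outside Theorems \ref{main} and \ref{complement}. The quintic surface is among them. In our argument the order $k$ is limited by the number of coefficients of $F$, while $b/p$ approaches $1/(n+1)$ only as $k\to\infty$. The method therefore does not reach these cases.
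\end{para}

\begin{para}{\it Notations and Terminology.}
We write $V=\CC^{n+1}$, and $S_j$ for the space of forms of degree $j$ on $V$. Its dual is $S_j^*=\Sym^jV\subset V^{\otimes j}$, and $z^j\in S_j^*$ is evaluation at $z\in V$. The Hilbert function of a subvariety $Z\subset\PP_n$ is $\rho_Z$. The coordinate on $\CC$ is $\zeta$, and $\partial=d/d\zeta$. The field of meromorphic functions on $\CC$ is $K$, and $W_K=W\otimes_\CC K$. The letter $e$ denotes an integer.
\end{para}

\section{\sc Heights Along an Entire Curve}

\begin{para}\label{heights}{\it Heights and Degrees.}
Fix a holomorphic map $f:\CC\to V-\{0\}$ whose components have finite order, and such that $[f]:\CC\to\PP_n$ is not a rational map. Its characteristic function $T(r)$ satisfies $T(r)/\log r\to\infty$. Fix an ultrafilter on $(1,\infty)$ containing the complement of every set of finite measure. In this section, limits in $r$ are taken along this ultrafilter. This way of turning characteristic functions into heights is in the spirit of \cite{Gu97}.

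Let $W$ be a finite-dimensional Hermitian space. The {\it height} of a nonzero $v\in W_K$ is
$$h(v)=\lim T(r,[v])/T(r)\in[0,\infty],$$
where $T(r,[v])$ is the characteristic function of the map $[v]$ to projective space. The height $h(E)$ of a subspace $E\subset W_K$ is that of its Pl\"ucker vector, and $h(0)=0$. For $g\in K$ we write $h(g)$ for the height of $(1,g)$. Nevanlinna's lemma on the logarithmic derivative gives the following.
\begin{equation}\label{ldl}
\begin{gathered}
\text{If the entries of $v\neq0$ are forms of degree $\ell$ in the}\\
\text{components of $f,\partial f,\partial^2f,\dots$, then $h(v)\leq\ell$.}
\end{gathered}
\end{equation}

We identify a holomorphic vector bundle on $\CC$ with its $K$-space of meromorphic sections, so that subbundles correspond to subspaces. By a {\it bundle} we mean a quotient $\cE=E/\tilde E$, where $\tilde E\subset E\subset W_K$ have finite height, with the induced Hermitian metric. Tensor products of bundles are bundles. Put $\deg\cE=h(\tilde E)-h(E)$. By Jensen's formula,
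$$
\deg\cE=\lim\frac1{T(r)}\Big(N(r,{\rm div}\,\sigma)-\frac1{2\pi}\int_0^{2\pi}\log\|\sigma(r\exp i\theta)\|\,d\theta\Big)
$$
for every nonzero meromorphic section $\sigma$ of $\det\cE$. Here $N$ counts zeroes minus poles. Subspaces of a bundle have degrees in $[-\infty,\infty)$. Those of degree $-\infty$ satisfy all our upper bounds trivially and will be ignored.

Call a linear map $\Theta$ between bundles {\it tame} if it is holomorphic and the mean of $\log^+\|\Theta\|$ over $|\zeta|=r$ is $o(T(r))$. Taking determinants in the last formula, we get for every subspace $B$ of the source
\begin{equation}\label{tame}
\deg B\leq\deg(B\cap\ker\Theta)+\deg\Theta(B).
\end{equation}
In particular,
$$h(E+\tilde E)+h(E\cap\tilde E)\leq h(E)+h(\tilde E).$$
Also, the degree of a subspace of a filtered bundle is at most the sum of the degrees of the subspaces that it induces in the graded pieces.

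If $h(E)<\infty$, then {\it the $K$-linear map $E\to W_K/E$ induced by $\partial$ is tame}. Indeed, it is the second fundamental form of the subbundle $E$, so it is holomorphic. Its norm is at most $\sum|g'/g|$, where $g$ runs through the ratios of the nonzero Pl\"ucker coordinates of $E$, and the lemma on the logarithmic derivative applies. If this map vanishes, then $E$ is spanned by constant vectors.

Finally, for a subspace $\cR$ of a bundle $\cE$ and for $\beta\geq0$, put
$$
\mu_\beta(\cE,\cR)=\sup_{0\neq E\subset\cE}\frac{\deg E+\beta\dim(E\cap\cR)}{\dim E},\qquad\mu(\cE)=\mu_0(\cE,0).
$$
\end{para}

The next two statements adapt the tensor product theorem to this setting. The use of invariant theory for this purpose is due to Bogomolov \cite{Bo78} and Ramanan--Ramanathan \cite{RR84}. For filtered and adelic versions see \cite{FW94}, \cite{To96} and \cite{CM20}.

\begin{lemma}\label{pure}
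Let $\cE_1,\dots,\cE_\ell$ be finite-dimensional $K$-spaces and let $0\neq\sigma\in\cE=\bigotimes_i\cE_i$. There are an integer $M\geq1$, subspaces $E_{ij}\subset\cE_i$ with $\sum_j\dim E_{ij}=M$ for each $i$, and a $\prod_iGL(\cE_i)$-equivariant linear map
$$
\Theta:\cE^{\otimes M}\to\bigotimes_{i,j}\textstyle\bigwedge^{\dim E_{ij}}\cE_i,
$$
defined over ${\mathbb Q}$, such that $\Theta(\sigma^{\otimes M})$ generates the line $\bigotimes_{i,j}\det E_{ij}$.
\end{lemma}

\begin{proof}
Let $G=\prod GL(\cE_i)$. For an $\ell$-tuple $\nu$ of partitions of $M$, let $\Gamma_\nu$ be the irreducible $G$-module of highest weight $\nu$. Consider the pairs $(M,\nu)$ for which some equivariant map $\cE^{\otimes M}\to\Gamma_\nu$ does not annihilate $\sigma^{\otimes M}$. Such a map can be chosen over ${\mathbb Q}$.

These are the pairs for which $\Gamma_\nu^*$ occurs in degree $M$ in the coordinate ring of $\overline{G\sigma}$ over $\bar K$. The invariants of a maximal unipotent subgroup in this ring form a finitely generated domain, by the Hadziev--Grosshans theorem \cite{Gr97}. So the pairs form a finitely generated semigroup, and the points $\nu/M$ are the rational points of a rational polytope. Choose a pair for which the Euclidean norm of $\nu/M$ is least, and let $v\in\Gamma_\nu$ be a nonzero image of $\sigma^{\otimes M}$.

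Each irreducible summand of $\Gamma_\nu\otimes\Gamma_\nu$ other than $\Gamma_{2\nu}$ has a highest weight of norm less than $|2\nu|$. By minimality, $v\otimes v\in\Gamma_{2\nu}$. By Kostant's theorem \cite{Li82}, this means that $v$ lies in the $G(\bar K)$-orbit of a highest weight vector. Embed $\Gamma_\nu$ in the product of the exterior powers given by the columns of the partitions. Then $v$ becomes a product of decomposable multivectors. The corresponding subspaces are determined by $v$, and so are defined over $K$.
\end{proof}

\begin{proposition}\label{tensor} {\rm(Tensor Product Inequality)}
Let $\cR_i\subset\cE_i$ be subspaces of bundles. Let $0\neq\sigma\in\bigotimes_i\cE_i$ be a sum of pure tensors, each having at least $b$ factors in the subspaces $\cR_i$. Then
$$
\deg(K\sigma)+b\beta\leq\sum_i\mu_\beta(\cE_i,\cR_i).
$$
Moreover, for bundles $\cG$ and $\cE$ and a subspace $\cR\subset\cE$,
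\begin{equation}\label{tensor2}
\mu_\beta(\cG\otimes\cE,\cG\otimes\cR)\leq\mu(\cG)+\mu_\beta(\cE,\cR).
\end{equation}
\end{proposition}

\begin{proof}
The map $\Theta$ of Lemma \ref{pure} is given by the same constant matrix in all frames. It is therefore holomorphic and of constant norm. By \eqref{tame},
$$M\deg(K\sigma)\leq\sum\deg E_{ij}.$$
Let $g_\tau\in G$ act by $\tau$ on each $\cR_i$ and by $1$ on a complement. Then $g_\tau\sigma$ is divisible by $\tau^b$, so $g_\tau\Theta(\sigma^{\otimes M})$ is divisible by $\tau^{Mb}$. The image under $g_\tau$ of a generator of $\det E_{ij}$ vanishes at $\tau=0$ to the exact order $\dim(E_{ij}\cap\cR_i)$. Hence
$$Mb\leq\sum\dim(E_{ij}\cap\cR_i).$$
The two inequalities, together with $\sum_j\dim E_{ij}=M$, give the first assertion. For the second, let $B\subset\cG\otimes\cE$. Apply the first assertion to a generator of $\det B\subset(\cG\otimes\cE)^{\otimes\dim B}$, with $b=\dim(B\cap(\cG\otimes\cR))$ and with the zero subspace in each factor $\cG$.
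\end{proof}

The following is an argument of Grauert--M\"ulich type.

\begin{lemma}\label{stable} {\rm(Differentiation of Extremal Subspaces)}
Let $v\in W_K$, let $A_j$ be the span of $v,\partial v,\dots,\partial^jv$, and let $\lambda,\beta>0$. On the subspaces of $W_K$ of finite height, the function
$$
\phi_j(E)=h(E)+\lambda\dim E-\beta\dim(E\cap A_j)
$$
has a smallest minimizer $E_j$. Moreover, $E_j+\partial E_j\subset E_{j+1}$.
\end{lemma}

\begin{proof}
The function $\phi_j$ is bounded below and satisfies
$$\phi_j(E+\tilde E)+\phi_j(E\cap\tilde E)\leq\phi_j(E)+\phi_j(\tilde E).$$
Take a minimizing sequence of constant dimension, with this dimension as small as possible. Intersections of its late terms again form minimizing sequences, so the sequence is eventually constant. Thus minimizers exist, and they are closed under intersection.

Let $\Theta:E_j\to W_K/E_{j+1}$ be the natural map. Let $E^-$ be its kernel and $E^+/E_{j+1}$ its image. By \eqref{tame} and linear algebra,
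\begin{align*}
h(E^-)+h(E^+)&\leq h(E_j)+h(E_{j+1}),\\
\dim E^-+\dim E^+&=\dim E_j+\dim E_{j+1}.
\end{align*}
Since $\Theta(E_j\cap A_j)$ lies in the image of $E^+\cap A_{j+1}$, we also have
$$
\dim\frac{E^+\cap A_{j+1}}{E_{j+1}\cap A_{j+1}}\geq\dim\frac{E_j\cap A_j}{E^-\cap A_j}.
$$
Hence $\phi_j(E^-)+\phi_{j+1}(E^+)\leq\phi_j(E_j)+\phi_{j+1}(E_{j+1})$. So $E^-$ minimizes $\phi_j$, and $E^-=E_j$. This proves $E_j\subset E_{j+1}$.

It follows that $\partial$ induces a tame $K$-linear map $E_j\to W_K/E_{j+1}$. Since $\partial A_j\subset A_{j+1}$, the same argument applies to this map and shows that it vanishes.
\end{proof}

\section{\sc Lower Bounds for Heights of Spaces of Functionals}

\begin{para}\label{standing}{\it Standing Assumptions.}
Let $f$ be as in \ref{heights}, and let $X$ be defined by $F\in S_d$, with $d\geq2$. We assume that one of the following holds.
\begin{itemize}
\item[(i)] $F(f)\equiv0$, and $X$ contains no line.
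\item[(ii)] $F(f)\equiv1$, and every line meets $X$ in at least three points.
\end{itemize}
Let $\rho(j)$ be the dimension of the linear span of the values of $f^j$. This is the Hilbert function of the Zariski closure of the image of $[f]$, and it is nondecreasing. Lifts with $F(f)\equiv1$ also occur in the work described in \cite[\S1.7]{GHX26}.
\end{para}

\begin{lemma}\label{lines} {\rm(Moving Lines)}
Every $2$-dimensional subspace $Y\subset V_K$ containing $f$ satisfies $h(Y)\geq1/(10d)$.
\end{lemma}

\begin{proof}
We may assume that $\tau=h(Y)$ is finite. Let $\omega$ be a holomorphic Pl\"ucker vector of $Y$ without zeroes. Choose linear forms $\ell_0,\ell_1$ such that $\Delta=\omega(\ell_0,\ell_1)\not\equiv0$ and $\ell_0(f)\not\equiv0$. Contracting $\omega$ with these forms gives $v_0,v_1\in Y$ with $\ell_i(v_j)=\delta_{ij}\Delta$. They are a basis of $Y(\zeta)$ wherever $\Delta(\zeta)\neq0$. With $x=\ell_1(f)/\ell_0(f)$, the vector $f$ is proportional to $v_0+xv_1$. Hence
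$$1\leq\tau+h(x).$$

The binary form $F(\xi_0v_0+\xi_1v_1)$ is nonzero, and its coefficient vector has height at most $d\tau$. Its roots $x_1,\dots,x_d\in\PP_1(\bar K)$ are algebroid functions. On finite covers of $\CC$ we divide all characteristic and counting functions by the number of sheets. The height of a product of linear forms is the sum of their heights, so $\sum h(x_i)\leq d\tau$. In case (i), $x$ is one of the roots, and $1\leq(d+1)\tau$.

In case (ii) we may assume that $x_1,x_2,x_3$ are distinct. Let $\chi$ be the cross ratio of $x,x_1,x_2,x_3$, viewed on the Riemann surface $\Sigma\to\CC$ of $K(x_1,x_2,x_3)$. Solving for $x$ gives $h(x)\leq h(\chi)+d\tau$.

We use two classical theorems. The Second Main Theorem on a finite cover \cite{Se34} bounds $T(r,\chi)$ by the truncated counting functions of $0,1,\infty$ plus the counting function of the ramification, up to the usual error term. Ullrich's theorem \cite{Ul32} bounds the ramification of the surface of a $\nu$-valued algebroid function by $2\nu-2$ times its characteristic function, up to $O(1)$.

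Since $[f]$ omits $X$, the function $\chi$ takes the values $0,1,\infty$ only over the zeroes of $\Delta$ or where two of $x_1,x_2,x_3$ coincide. After division by $T(r)$, these points contribute at most $\tau+2d\tau$ in the limit. The conjugates of $x_i$ are again roots, so the ramification of $K(x_i)$ contributes at most $2d\tau$. The ramification of $\Sigma$ contributes at most $6d\tau$, because
$$1-1/{\rm lcm}(m_1,m_2,m_3)\leq\sum(1-1/m_i)$$
for any ramification indices $m_i$. Thus $h(\chi)\leq\tau+8d\tau$, and $1\leq(9d+2)\tau\leq10d\tau$.
\end{proof}

\begin{lemma}\label{orderzero} {\rm(Functionals of Order Zero)}
Let $\ell\geq1$ and $0\leq y\leq\frac12$, and assume that $\beta_0=\ell-10y^2d$ is nonnegative. Then
$$\mu_{\beta_0}\big((S_\ell^*)_K,Kf^\ell\big)\leq1-y.$$
\end{lemma}

\begin{proof}
All subspaces of $(S_\ell^*)_K$ have degree $\leq0$, so only subspaces $E\ni f^\ell$ matter. Put $B=E/Kf^\ell$, so that $\deg B=\ell-h(E)$. It suffices to prove
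\begin{equation}\label{goal}
\deg B\leq(1-y)\dim B+y+10y^2d.
\end{equation}
For any $Y\subset V_K$ of finite height, the natural map
$$\Sym^\ell V_K/\Sym^\ell Y\to\Sym^{\ell-1}V_K\otimes(V_K/Y)$$
is tame and injective. By \eqref{tensor2}, $\mu(\Sym^\ell V_K/\Sym^\ell Y)\leq\mu(V_K/Y)$. If $\mu(V_K/Kf)\leq\frac12$, then \eqref{goal} follows by taking $Y=Kf$.

Every subspace of $V_K/Kf$ has degree $\leq1$. So in the remaining case there is a $2$-dimensional $Y\ni f$ with $\tau=h(Y)<\frac12$. Then $\mu(V_K/Y)\leq\tau$, and the image of $B$ modulo $\Sym^\ell Y$ has degree at most half its dimension. By \eqref{tame} we may therefore assume that $B\subset\Sym^\ell Y/Kf^\ell$. This bundle embeds tamely in $\Sym^{\ell-1}Y\otimes(Y/Kf)$, and $\deg(Y/Kf)\leq1$. With $m=\dim B\leq\ell$, we claim that
$$\deg B\leq m-\tau m(m-1)/4.$$
If $\mu(Y)\leq-\tau/2$, this follows from \eqref{tensor2}. Otherwise there is a line $L\subset Y$ with $-\tau/2<\deg L\leq0$. Then $\Sym^{\ell-1}Y$ has a filtration with graded pieces $L^{\ell-1-i}\otimes(Y/L)^i$ of degree $\leq-i\tau/2$. The subspace $B$ has nonzero image in exactly $m$ graded pieces, and the claim follows again.

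Finally, $ym-\tau m(m-1)/4\leq y+y^2/\tau$, and $1/\tau\leq10d$ by Lemma \ref{lines}. This proves \eqref{goal}.
\end{proof}

\begin{proposition}\label{height} {\rm(Functionals of High Order)}
Let $1\leq e<d$, $k\geq1$ and $c\geq1$ be integers. Let $\kappa>0$ and $0\leq y\leq\frac12$. Put
$$
\lambda=1-y+\kappa,\qquad\beta=d-e-10y^2d-\lambda c/k.
$$
Assume that $\beta>0$ and that
\begin{equation}\label{room}
\rho(e)>(2k+1)(1+e/\kappa)+c.
\end{equation}
Let $C\subset S_d^*$ be a complex subspace of dimension $\leq c$, and let $\bar A_j$ be the span of the classes of $f^d,\partial f^d,\dots,\partial^jf^d$ in $(S_d^*/C)_K$. Then $\dim\bar A_k=k+1$ and
$$
\mu_\beta\big((S_d^*/C)_K,\bar A_k\big)\leq\lambda.
$$
\end{proposition}

\begin{proof}
{\it Step 1: a filtration in degree $e$.} Apply Lemma \ref{stable} to $v=f^e$, with $\kappa$ in place of $\lambda$ and a number larger than $(2k+1)(e+\kappa)$ in place of $\beta$. Call the minimizers $H_j$, and put $H_{-1}=0$. Let $A_j^e$ be the span of $f^e,\dots,\partial^jf^e$. By \eqref{ldl}, $h(A_j^e)\leq(j+1)e$.

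For $j\leq2k$ we have $H_j\supset A_j^e$, since otherwise adding $A_j^e$ would lower $\phi_j$. Thus $H_j$ is the smallest minimizer of $h+\kappa\dim$ among the subspaces containing $A_j^e$. Comparing $H_j$ with $A_j^e$ and with larger subspaces gives
$$
\dim H_j\leq(j+1)(1+e/\kappa)<\rho(e),\qquad\mu\big((S_e^*)_K/H_j\big)\leq\kappa.
$$

We claim that $\partial^jf^e\notin H_{j-1}$ for $0\leq j\leq2k$. This is clear for $j=0$. If it fails for some $j\geq1$, then $H_{j-1}$ is also a minimizer at level $j$, so $H_{j-1}=H_j$. By Lemma \ref{stable} this space is stable under $\partial$, and so it is spanned by constant vectors. It contains $f^e$, so its dimension is at least $\rho(e)$, a contradiction.

\smallskip
{\it Step 2: the bound without $C$.} Put $\beta_0=d-e-10y^2d$, and let $A_j\subset(S_d^*)_K$ be the span of $f^d,\dots,\partial^jf^d$. We show that every $E\subset(S_d^*)_K$ satisfies
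\begin{equation}\label{noC}
\beta_0\dim(E\cap A_{2k})\leq h(E)+\lambda\dim E.
\end{equation}
We have $S_d^*\subset S_e^*\otimes S_{d-e}^*$, with $f^d=f^e\otimes f^{d-e}$. Filter the tensor product by the spaces $H_j\otimes S_{d-e}^*$, $0\leq j\leq2k$, followed by the whole space. The graded pieces are of the form $\cG_j\otimes S_{d-e}^*$, with $\mu(\cG_j)\leq\kappa$. Let $B_j$ be the subspaces induced in them by $E$. Lemma \ref{orderzero} and \eqref{tensor2} give
$$
\deg B_j+\beta_0\dim\big(B_j\cap(\cG_j\otimes f^{d-e})\big)\leq\lambda\dim B_j.
$$
By the Leibniz rule and Step 1, an element $\sum_{i\leq j}g_i\partial^if^d$ with $j\leq2k$ and $g_j\neq0$ lies in the $j$-th step of the filtration. Its class there is $g_j\partial^jf^e\otimes f^{d-e}$, which is nonzero. Hence
$$\dim(E\cap A_{2k})\leq\sum_j\dim\big(B_j\cap(\cG_j\otimes f^{d-e})\big).$$
Summing over $j$ proves \eqref{noC}.

\smallskip
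{\it Step 3: passage to the quotient.} The values of $f^d$ modulo $C$ span a space of dimension at least $\rho(d)-c>2k+1$. If $\bar A_j=\bar A_{j+1}$, then $\bar A_j$ is spanned by constant vectors and contains all these values. It follows that $\dim\bar A_{2k}=2k+1$.

Apply Lemma \ref{stable} to the class of $f^d$, with the given $\lambda$ and $\beta$. We must show that $\phi_k\geq0$. Suppose that $\phi_k(E_k)<0$. Then $E_k\cap\bar A_k$ contains some $w\neq0$. The vectors $w,\partial w,\dots,\partial^kw$ are independent and lie in $E_{2k}\cap\bar A_{2k}$. The preimage of $E_{2k}$ in $(S_d^*)_K$ has the same height as $E_{2k}$, and its dimension is larger by at most $c$. Applying \eqref{noC} to it, we get
$$
\phi_{2k}(E_{2k})\geq(\beta_0-\beta)(k+1)-\lambda c=\lambda c/k>0=\phi_{2k}(0).
$$
This contradicts the minimality of $E_{2k}$.
\end{proof}

\section{\sc Construction of the Auxiliary Polynomial}

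\begin{para}\label{jets}{\it Jet Coordinates and Parameters.}
Let $u=(u_1,\dots,u_k)\in V^k$, and give the components $u_{ij}$ of $u_j$ the weight $j$. For $F\in S_d$ define polynomials $F_j(z,u)$, $1\leq j\leq k$, by requiring
$$(F\circ\gamma)^{(j)}=F_j(\gamma,\gamma',\dots,\gamma^{(k)})$$
for all curve germs $\gamma$ in $V$. Then $F_j$ has weight $j$, and it is the sum of $\sum_iF_{z_i}(z)u_{ij}$ and terms not involving $u_j,\dots,u_k$. So if $F_{z_0}(z)\neq0$, the functions $F_j(z,\cdot)$ and the $u_{ij}$ with $i\geq1$ form a system of polynomial coordinates on $V^k$. The same holds with any other index in place of $0$. Let $I_{F,z}\subset\CC[u]$ be the ideal generated by the $F_j(z,\cdot)$.

Given positive integers $k$ and $t$, put
\begin{equation}\label{param}
\begin{aligned}
p&=\lceil(n+1)k(1+\log k)\rceil,&D&=2dkp,\\
J&=\lceil(t+2)\log(D+1)\rceil,&b&=\lfloor k\log(k/3J)\rfloor,
\end{aligned}
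\end{equation}
and assume that $b\geq1$. Let $F$ be nonsingular and let $Z\subset\PP_n$ be irreducible, with affine cone $\hat Z$. We do not require $Z\subset X$. Define
$$
\cP(Z,F)=\{P\in\CC[u]:\ \deg P\leq p,\ P\in I_{F,z}^b\text{ for all }z\in\hat Z-\{0\}\}.
$$
Since $F_j$ is homogeneous in $(z,u)$, this space contains the homogeneous components of each of its elements.
\end{para}

\begin{proposition}\label{auxiliary} {\rm(Existence of the Auxiliary Polynomial)}
If $\rho_Z(D)\leq\binom{D+t}t$, then $\cP(Z,F)\neq0$.
\end{proposition}

\begin{proof}
We may assume that $F_{z_0}\not\equiv0$ on $\hat Z$. Put $w_j=F_j(z,u)$, and let $\tilde u$ denote the $u_{ij}$ with $i\geq1$. Then $F_{z_0}^{2j-1}u_{0j}$ is a polynomial in $z,w,\tilde u$ of weight $j$, and of degree at most $(2j-1)d$ in $z$. This follows by induction on $j$, because every monomial of $F_j-F_{z_0}u_{0j}$ has its denominator cleared by $F_{z_0}^{2j-2}$.

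So if $P$ has weight $m$ and degree $\leq p$, then $F_{z_0}^{2m}P$ is a combination of monomials of weight $m$ in $w,\tilde u$. The coefficients are polynomials in $z$ of degree at most $2md\leq D$, depending linearly on $P$. We require that the coefficient of every monomial of degree $<b$ in $w$ vanish on $\hat Z$. Then $P\in I_{F,z}^b$ for $z$ in a dense subset of $\hat Z-\{0\}$. By \ref{jets} this condition is closed in $z$, so $P\in\cP(Z,F)$. Each coefficient gives at most
$$\Lambda=(D+1)\rho_Z(D)\leq(D+1)^{t+1}$$
linear equations.

Let $M_m$ be the number of monomials in $u$ of weight $m$ and degree $\leq p$. Let $N_m$ be the number of those of weight $m$ whose degree in $u_{01},\dots,u_{0k}$ is $<b$. It suffices to find $m$ with $M_m>\Lambda N_m$.

Put $q=\exp(-1/k)$, and choose a monomial at random with probability proportional to $q^{\rm weight}$. The exponents of the $u_{ij}$ are then independent geometric random variables, with means $q^j/(1-q^j)\leq k/j$. The expected degree is at most $p$, so by Markov's inequality
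$$\Pr(\text{degree}\leq p)\geq\frac1{p+1}.$$
Let $\xi$ be the degree in $u_{01},\dots,u_{0k}$. Applying Markov's inequality to $q^{J\xi}$ gives
$$
\Pr(\xi<b)\leq q^{-Jb}\prod_{j=1}^k\frac{1-q^j}{1-q^{j+J}}=q^{-Jb}\prod_{j=1}^J\frac{1-q^j}{1-q^{k+j}}.
$$
Here $q^{-b}\leq k/3J$, $1-q^j\leq j/k$ and $1-q^{k+j}>1/1.6$. Also $J!\leq(2J/3)^J$, since $J\geq3$. Therefore
$$\Pr(\xi<b)\leq(3.2/9)^J<\exp(-J),$$
and $\Lambda\Pr(\xi<b)<1/(D+1)<1/(p+1)$. This means that $\sum_mq^m(M_m-\Lambda N_m)>0$.
\end{proof}

We shall take for $Z$ a variety which contains the entire curve and is defined by equations of a small degree $a$. Such a variety depends on $F$, but it has few moduli. Let $\cH(a,\rho_0)$ be the set of irreducible $Z\subset\PP_n$ of positive dimension, with $\rho_Z(a)=\rho_0$, which are components of the common zero-set of the forms of degree $a$ vanishing on them.

\begin{lemma}\label{family} {\rm(Variation of the Equation)}
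Fix $a,\rho_0,k,p,b$. There is a Zariski-closed subset of $S_d$ of codimension $>d$ with the following property. For every nonsingular $F$ outside it and every $Z\in\cH(a,\rho_0)$, there is a locally closed submanifold $U\ni F$ of $S_d$, of codimension at most $n\rho_0+d$, over which the spaces $\cP(Z,G)$, $G\in U$, form a holomorphic vector bundle.
\end{lemma}

\begin{proof}
By B\'ezout's theorem the members of $\cH=\cH(a,\rho_0)$ have degree $\leq a^n$. By Chevalley's theorem $\cH$ is a constructible subset of a finite union of Chow varieties.

Let $Z\in\cH$, and take $n$ general forms of degree $a$ vanishing on $Z$. Away from the base locus of all such forms, they have only finitely many common zeroes. So $Z$ is a component of their zero-set. Conversely, an $n$-tuple of forms arises in this way from only finitely many $Z$. Hence
$$\dim\cH+n(\dim S_a-\rho_0)\leq n\dim S_a,$$
that is, $\dim\cH\leq n\rho_0$.

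The condition $P\in\cP(Z,F)$ is constructible in $(Z,F,P)$. By generic smoothness and Noetherian induction, the set of pairs $(Z,F)$ with $F$ nonsingular is a finite union of irreducible smooth strata with two properties: on each stratum $\cP$ is a vector bundle, and the projection to $\cH$ has constant rank. Discard the closures of the images in $S_d$ of the strata of dimension $<\dim S_d-d$. For any remaining $F$, let $U$ be the fiber over $Z$ of the stratum containing $(Z,F)$. Its dimension is at least $\dim S_d-d-n\rho_0$.
\end{proof}

To verify \eqref{room} we use a standard triangulation estimate for sumsets (compare \cite{MR10}).

\begin{lemma}\label{growth}
If $Z\subset\PP_n$ is irreducible and $\dim Z\geq2$, then for all positive integers $a$ and $m$
$$\rho_Z(ma)\geq\tfrac16(m-1)(m-2)\rho_Z(a).$$
\end{lemma}

\begin{proof}
At a nonsingular point of $Z$, take local coordinates which are among the affine coordinates centered at that point. To each form not vanishing on $Z$, attach the lexicographically least exponent in the Taylor series of its dehomogenization. The forms of degree $j$ give a set $\Gamma_j$ of exactly $\rho_Z(j)$ exponents, and $\Gamma_i+\Gamma_j\subset\Gamma_{i+j}$.

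The set $\Gamma_a$ contains $0$ and the unit vectors. So some linear map to ${\mathbb R}^2$ is injective on it and has non-collinear image. Triangulate the convex hull of the image, using all its points as vertices. There are at least $\rho_Z(a)-2\geq\rho_Z(a)/3$ triangles. A triangle with vertices $\gamma_1,\gamma_2,\gamma_3$ yields $\binom{m-1}2$ points $\sum m_i\gamma_i$ with $m_i\geq1$ and $\sum m_i=m$. These lie in the interior of its $m$-fold dilate, so all the points obtained are distinct. They all belong to the image of $\Gamma_{ma}$.
\end{proof}

\section{\sc Hyperbolicity from the Leading Form of the Auxiliary Polynomial}

\begin{proposition}\label{basic} {\rm(Basic Inequality)}
Let $F$ be nonsingular. Assume \ref{standing} and the numerical hypotheses of Proposition \ref{height}. Suppose that $Z$ contains the image of $[f]$, and that $U\ni F$ is a submanifold of $S_d$ of codimension $\leq c$. If there is a holomorphic family $P_G\in\cP(Z,G)$, $G\in U$, with $P_F\neq0$, then
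$$b\beta\leq(1+\lambda)p.$$
\end{proposition}

\begin{proof}
We may assume that $P_G$ is homogeneous of degree $p'\leq p$, and that $f_0\not\equiv0$. Parametrize $U$ near $F$ by $G(s)=F+s+O(|s|^2)$, with $s\in T_FU$. Let $C\subset S_d^*$ be the annihilator of $T_FU$. For $\eta\in V^k$ put
\begin{align*}
u(\eta)&=(\partial f+f_0\eta_1,\dots,\partial^kf+f_0\eta_k),\\
\Pi(s,\eta)&=P_{G(s)}(u(\eta)),\qquad\Phi_j(s,\eta)=G(s)_j(f,u(\eta)).
\end{align*}
These are power series in $(s,\eta)$ with coefficients in $K$. The linear forms in $(s,\eta)$ make up the space
$$\cE=\big((S_d^*/C)\oplus(V^k)^*\big)_K.$$
Let $Q\in\Sym^\nu\cE$ be the nonzero homogeneous part of $\Pi$ of lowest degree. Since $\Pi(0,\eta)$ is a nonzero polynomial of degree $p'$, we have $\nu\leq p$. The coefficients of $Q$ are forms of degree $p'$ in $f$ and its derivatives, so $h(Q)\leq p$ by \eqref{ldl}.

Since $F(f)$ is constant, $\Phi_j(0,0)=0$ for $1\leq j\leq k$. Let $R_j\in\cE$ be the linear part of $\Phi_j$, and let $\cR$ be the span of the $R_j$. Fix $\zeta$ with $f_0(\zeta)\neq0$. By \ref{jets}, the functions $s$, $\Phi_1,\dots,\Phi_k$ and suitable components of $\eta$ are local coordinates at the origin. As $P_{G(s)}\in I_{G(s),f(\zeta)}^b$ for all small $s$, the series $\Pi$ lies in $(\Phi_1,\dots,\Phi_k)^b$. Hence $Q$ lies in $(R_1,\dots,R_k)^b$ at all $\zeta$ outside a discrete set, and therefore over $K$.

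The first component of $R_j$ is the class of $\partial^jf^d$. So the projection $\cE\to(S_d^*/C)_K$ maps $\cR$ injectively into $\bar A_k$. If $E\subset\cE$ has projection $E_1$, then
$$
\deg E\leq\deg E_1,\qquad\dim E\geq\dim E_1,\qquad\dim(E\cap\cR)\leq\dim(E_1\cap\bar A_k).
$$
Proposition \ref{height} now gives $\mu_\beta(\cE,\cR)\leq\lambda$. Applying Proposition \ref{tensor} to $Q\in\cE^{\otimes\nu}$, we obtain
$$b\beta-p\leq b\beta-h(Q)\leq\nu\lambda\leq p\lambda.\qedhere$$
\end{proof}

\begin{para}{\it Proof of Theorem \ref{criterion}.}
We call the alternative $d\geq100(n+100)$ Case I, and the other alternative of \eqref{range} Case II. Choose parameters according to the following table, for each integer $\rho_0$ with $3\leq\rho_0\leq\dim S_a$.
$$
\begin{array}{c|ccccc}
&a&k&e&\kappa&y\\ \hline
\text{Case I}&1&\rho_0\lfloor d/9\rfloor&\lfloor d/2\rfloor&3&0\\
\text{Case II}&10^4&\rho_0\lceil\sqrt d\,\rceil&a\lfloor d/a^2\rfloor&10^{-4}&1/50
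\end{array}
$$
Put $c=n\rho_0+d$, and let $t$ be the least integer with $\rho_0\leq\binom{a+t}a$. Define $p,D,J,b$ by \eqref{param}. The estimates below, which involve only $n$, $d$ and $\rho_0$, show that $b\geq1$.

Take the union of the finitely many closed sets given by Lemma \ref{family}. Let $\cZ$ be the set of hypersurfaces all of whose equations lie in this union. It is closed and has codimension $>d$. For a nonsingular $X\notin\cZ$, choose an equation $F$ outside the union.

\smallskip
{\it Reduction to the basic inequality.} Suppose that (a) or (b) fails. By the theorems of Brody \cite{Br78} and Green \cite{Gr77}, there is a nonconstant holomorphic map with bounded derivative from $\CC$ to $X$ or, in case (b), to $\PP_n-X$. If this map is rational, we precompose it with the exponential function. In either case it has finite order. Clearing denominators with a canonical product, we lift it to a map $f:\CC\to V-\{0\}$ with components of finite order.

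If the curve omits $X$, then $F(f)=\exp g$ for a polynomial $g$, and we replace $f$ by $\exp(-g/d)f$. Thus $F(f)\equiv0$ or $F(f)\equiv1$. The hypotheses of (a) and (b), applied to lines, show that \ref{standing} holds.

Let $Z'$ be a component, containing the image of $[f]$, of the zero-set of all forms of degree $d$ which vanish on $f$. Then $\deg Z'\leq d^n$, and $\rho_{Z'}(j)=\rho(j)$ for $j\leq d$. If $Z'$ were a curve, $[f]$ would lift to its normalization, and Picard's theorem would contradict the hypothesis of (a) or (b). So $\dim Z'\geq2$. In particular $\rho_0:=\rho(a)\geq3$, and Lemma \ref{growth} gives
\begin{equation}\label{rhoe}
\rho(e)\geq\tfrac16(e/a-1)(e/a-2)\rho_0.
\end{equation}

Define $Z$ in the same way, using the forms of degree $a$. Then $Z\in\cH(a,\rho_0)$. By Macaulay's theorem \cite[Theorem 4.2.10]{BH93}, the bound $\rho_Z(j)\leq\binom{j+t}t$ passes from $j=a$ to all $j\geq a$. Hence $\cP(Z,F)\neq0$ by Proposition \ref{auxiliary}. Lemma \ref{family} then supplies, near $F$, the family required in Proposition \ref{basic}. To reach a contradiction, it remains to check \eqref{room} and the inequality $b\beta>(1+\lambda)p$.

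\smallskip
{\it Case I.} Here $d\geq10^4$, $\rho_0\leq n+1\leq d/100$, $t=\rho_0-1$, $c\leq0.35\rho_0d$ and $\lambda=4$. By \eqref{rhoe},
$$
\rho(e)\geq\rho_0\frac{(d-3)(d-5)}{24}>\rho_0\Big(\frac{d^2}{27}+d\Big)\geq(2k+1)\Big(1+\frac e3\Big)+c,
$$
which is \eqref{room}. Also $\beta\geq d/2-13$.

From $k\leq d^2/900$ we get $1+\log k\leq2\log d-5.8$ and $D+1\leq d^7$. Hence $J\leq10\rho_0\log d$, and
$$
\log\frac k{3J}\geq\log d-\log(271\log d)\geq0.105\,(2\log d-5.8).
$$
The last inequality holds at $d=10^4$, and the difference of its two sides increases with $d$. Thus $b/p\geq0.104/(n+1)$, and
$$
\frac{b\beta}p\geq\frac{10.4}d\Big(\frac d2-13\Big)>5=1+\lambda.
$$

\smallskip
{\it Case II.} Put $\varepsilon=10^{-4}=1/a$. Here $d\geq\exp(10^6)$, $n+1\leq d/2+2$, $e\leq\varepsilon d$ and $\lambda=0.9801$. By \eqref{rhoe}, $\rho(e)\geq10^{-17}\rho_0d^2$, whereas the right-hand side of \eqref{room} is at most $4\rho_0d^{3/2}$. So \eqref{room} holds. Since $c/k\leq2\sqrt d$,
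$$\beta\geq(1-0.0001-0.004)\,d-2\sqrt d\geq0.9958\,d.$$

The minimality of $t$ gives $t^a/a!\leq\binom{a+t-1}a<\rho_0\leq k$, so $t\leq ak^\varepsilon$. From $d\leq k^2$ we get $p\leq k^4$ and $D+1\leq k^8$. Hence $J\leq10^5k^\varepsilon\log k$. As $\log k\geq5\cdot10^5$,
$$
\log\frac k{3J}\geq(1-\varepsilon)\log k-\log(3\cdot10^5\log k)\geq(1-2\varepsilon)(1+\log k).
$$
Thus $b/p\geq(1-3\varepsilon)/(n+1)$, and
$$
\frac{b\beta}p\geq\frac{0.9955\,d}{d/2+2}>1.99>1+\lambda.
$$
Both cases contradict Proposition \ref{basic}.\qed
\end{para}

\begin{para}{\it Proof of Theorem \ref{main}.}
A very general hypersurface of degree $d$ in $\PP_n$ contains no curve of geometric genus $\leq1$ if $n\geq3$ and $d\geq2n$ \cite{Cl86}, or if $n\geq6$ and $d\geq2n-2$ \cite{Pa04}. These two results cover the range \eqref{range}.

Curves of degree $\leq d^n$ are parametrized by finitely many Chow varieties, on which the geometric genus is a constructible function. So the hypersurfaces containing such a curve of genus $\leq1$ form a constructible set. This set misses the very general point, and so it is not Zariski dense. Theorem \ref{criterion}(a) applies to every nonsingular hypersurface outside its closure and outside $\cZ$.\qed
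\end{para}

\begin{para}{\it Proof of Theorem \ref{complement}.}
The hypothesis of Theorem \ref{criterion}(a) holds generically. For $n\geq3$ this was just shown, and for $n=2$ it follows from the genus formula.

For very general $X$ of degree $d\geq2n+1$, every curve in $\PP_n-X$ is of logarithmic general type \cite{PR07}. In particular, the normalization of every rational curve has at least three points over $X$. For curves of degree $\leq d^n$ this is a constructible condition on $X$, as one sees by normalizing the universal curve over a finite stratification. So it holds generically, and Theorem \ref{criterion}(b) applies.\qed
\end{para}

\begin{remark}
Suppose that $n\geq9\cdot10^{13}$ and that \eqref{range} holds. By \cite[Theorem 1.1]{GHX26}, the nonsingular nonhyperbolic hypersurfaces form a set of real Hausdorff codimension $2(d-2n+3)$. By Theorem \ref{criterion}, the part of this set outside $\cZ$ is constructible, while $\cZ$ has codimension $>d$. So the Zariski closure of the whole set has complex codimension exactly $d-2n+3$.
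\end{remark}

\end{document}
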